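\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newtheorem{main}{Main Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{aver}[thm]{The Averaging Lemma}
\newtheorem{smoo}[thm]{The Smoothing Lemma}
\newtheorem{link}[thm]{The Linking Lemma}
\newtheorem{qs}{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{The space of smooth actions of $\Z^d$ on a one-dimensional manifold is path-connected and locally path-connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

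\begin{document}
\maketitle

\noindent{\bf Abstract.} We prove that the space of $C^\infty$ actions of $\Z^d$ on the closed interval or on the circle is path-connected and locally path-connected. For the circle, the second property answers a question of Rosenberg. We also obtain path-connectedness on the interval in class $C^r$ for every integer $r\ge2$, and connectedness on the circle in class $C^2$.

\smallskip
\noindent{\bf MSC 2020:} 37C05, 37C10, 37C85, 37E05, 37E10, 57R30.

\section*{Introduction}

Let $M$ be the closed interval or the circle. An action of $\Z^d$ on $M$ will always mean a $d$-tuple of commuting orientation-preserving diffeomorphisms. Foliation theory has raised two questions about the space of smooth actions. The first is whether it is path-connected. By \cite{Ey}, a positive answer on the interval implies that two smooth codimension-one foliations of a closed $3$-manifold with homotopic plane fields are joined by a path of smooth foliations. The second, due to Rosenberg, is whether the space of smooth $\Z^2$ actions on the circle is locally path-connected. We refer to \cite{EN} for an account of both.

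To our knowledge, the best results so far are the following:
\begin{itemize}
\item Path-connectedness holds on both manifolds in class $C^1$ (Navas \cite{Na}) and in class $C^{1+ac}$ (Eynard-Bontemps and Navas \cite{EN}). The latter article also proves it for real-analytic actions on the interval.
\item On the interval, connectedness holds in class $C^\infty$ (Bonatti and Eynard-Bontemps \cite{BE}) and in class $C^2$ \cite{EN}.
\item On the circle, smooth actions are linearizable under Diophantine conditions \cite{He,Yo1,FK}. Yoccoz \cite{Yo2} showed that a single diffeomorphism with irrational rotation number is a limit of conjugates of the rotation, and Benhenda \cite{Be} treated some commuting pairs. An almost reducibility theorem announced by Avila and Krikorian is unpublished.
\item For a single diffeomorphism with periodic points, almost reducibility is studied in \cite{EM}, and with a loss of derivatives in \cite{EN2}.
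\end{itemize}

We answer both questions.

\begin{main}\label{t:A}
The space of $C^\infty$ actions of $\Z^d$ on the closed interval or on the circle is path-connected.
\end{main}

\begin{main}\label{t:B}
The space of $C^\infty$ actions of $\Z^d$ on the closed interval or on the circle is locally path-connected.
\end{main}

The proof also extends Yoccoz's density theorem to $\Z^d$: a smooth action containing an element with irrational rotation number is a $C^\infty$ limit of smooth conjugates of the corresponding action by rotations. Part of the method survives in finite regularity.

\begin{thmC}
For every integer $r\ge2$, the space of $C^r$ actions of $\Z^d$ on the closed interval is path-connected. The space of $C^2$ actions of $\Z^d$ on the circle is connected.
\end{thmC}

The second assertion and its proof answer Questions 1 and 3 of \cite{EN}.

Let us describe the strategy. An action with fixed points has two natural time coordinates. Szekeres' coordinate \cite{Sz} is exactly invariant, but its vector field need not be smooth \cite{Se}. The one given by a formal logarithm, as in Takens' work \cite{Ta}, has a smooth vector field, and we make it invariant up to errors smaller than every power of the \emph{local} displacement. Convex interpolation between the two deforms the action into a smooth flow. Averaging and interpolating conjugacies are ideas from \cite{He,Na,EN}. Our addition is to perform them in these coordinates, where no regularity is lost.

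Without fixed points, we build almost invariant coordinates at smaller and smaller scales, starting from Yoccoz's estimates \cite{Yo1}. Consecutive ones cannot always be interpolated. When they cannot, the rotation numbers are extremely close to rationals, and we pass through an action with finite image, which is built from a minimal spanning tree. All estimates are uniform, and this yields the local statement.

Sections \ref{s:forms} to \ref{s:circle} prove the Main Theorem \ref{t:A}, Section \ref{s:local} the Main Theorem \ref{t:B}, and Section \ref{s:finite} Theorem C. Our argument for the circle loses derivatives, so it leaves the following open.

\begin{qs}
For $2\le r<\infty$, is the space of $C^r$ actions of $\Z^d$ on the circle path-connected?
\end{qs}

\section{Notation and terminology}

Until Section \ref{s:finite}, all diffeomorphisms are smooth. We denote by $e_1,\dots,e_d$ the basis of $\Z^d$, by $T_c$ the translation by $c$, and by $\exp Y$ the time-$1$ map of a vector field $Y$. We let $|\f|_k(x):=\max_{j\le k}|D^j\f(x)|$. A circle map with fixed points is identified with its lift having fixed points.

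Our estimates concern families of objects, whose index is usually omitted. A family of functions is \emph{bounded} if the derivatives of each order are uniformly bounded. A family of diffeomorphisms $g$ is bounded if $\log Dg$ is. Constants $C,C_k,\dots$, including those implicit in $O(\cdot)$ and $\asymp$, depend only on their indices and on the bounds of the data. For a positive function $v$,
$$\f=O(v^\infty)\quad\text{means}\quad |\f|_k\le C_{k,N}\,v^N\ \text{ for all }k,N.$$
If $v=|\gamma-\id|$ for a diffeomorphism $\gamma$, such a function $\f$ on $\{v\ne0\}$ extends smoothly by zero, since $v$ is at most a constant times the distance to the fixed set.

We use three standard facts.

\smallskip\noindent\emph{Interpolation.} On an interval of length $l$, if $|\f|\le A$ and $l^k|D^k\f|\le B$, then $l^j|D^j\f|\le C_k(A+A^{1-j/k}B^{j/k})$ for $j\le k$. In particular, a bounded family that is $C^0$-small is $C^\infty$-small. Also, if $v\le C$, $\log v$ is uniformly Lipschitz, $\f$ is bounded and $|\f|\le C_Nv^N$ for all $N$, then $\f=O(v^\infty)$.

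\smallskip\noindent\emph{Composition.} If $x_l=g_l(x_{l-1})$ and $S:=\sum_l|\log Dg_l|_k(x_{l-1})\le B$, then
\begin{equation}\label{e:comp}
|\log D(g_n\circ\dots\circ g_1)|_k(x_0)\le C(k,B)\,S.
\end{equation}
This follows from the chain rule by induction on $k$.

\smallskip\noindent\emph{Kopell's lemma} \cite{Ko}. If a $C^2$ diffeomorphism of $[a,b)$ fixes only $a$, then a $C^1$ diffeomorphism commuting with it and fixing an interior point is the identity.

\section{The starting idea: almost invariant forms}\label{s:forms}

Let $\gamma$ be a bounded diffeomorphism of an interval, or a lift of a circle diffeomorphism, with bounded displacement $u:=\gamma-\id$. Then $u(y)\asymp u(x)$ for $y$ between $x$ and $\gamma(x)$, and $u\circ g\asymp u$ for every bounded $g$ commuting with $\gamma$. A form $\omega=a\,dx/u$, defined on some components of $\{u\ne0\}$, is \emph{admissible} if $a>0$, $\log a$ is bounded and
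$$\int_x^{\gamma(x)}\omega=1+O(|u|^\infty).$$

\begin{lem}\label{l:log}
{\rm(i)} There is an admissible form for which $a$ is smooth on the whole manifold.

{\rm(ii)} Any two admissible forms satisfy $\tilde a-a=O(|u|^\infty)$. If $\omega$ is admissible and $g$ is bounded and commutes with $\gamma$, then $g^*\omega$ is admissible.
\end{lem}

\begin{proof}
For $s\in[0,1]$ let $r_s(x):=1-s+s\int_0^1D\gamma(x+ss'u(x))\,ds'$. Then $\log r_s$ is bounded and $u(x+su(x))=r_s(x)u(x)$. Hence
$$\cA b(x):=\int_0^1\frac{b(x+su(x))}{r_s(x)}\,ds\quad\text{equals}\quad\int_x^{\gamma(x)}\frac{b}{u}\,dy\quad\text{where }u(x)\ne0.$$
For bounded $b$ we have $\cA(u^nb)=u^n(c_nb+u\tilde b)$, where $c_n:=\int_0^1r_s^{n-1}ds\asymp1$ and $\tilde b$ is bounded. By induction we get bounded functions $b_0=1/c_0,b_1,\dots$ and $\varrho_n$ such that
\begin{equation}\label{e:trunc}
a_n:=\sum_{j<n}u^jb_j\quad\text{satisfies}\quad\cA a_n=1+u^n\varrho_n.
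\end{equation}
Each $C^k$ norm of $a_n$ and $\varrho_n$ depends on finitely many derivatives of $\gamma$.

Let $\chi$ be a bump function equal to $1$ near $0$, and put $a:=b_0+\sum_{n\ge1}\chi(u/\eta_n)u^nb_n$. Choose $\eta_n$, depending only on the bounds, so that for $k<n$ the $k$-th derivative of the $n$-th term is at most $2^{-n-1}(\inf b_0)|u|^{n-k-1}$. Then $\log a$ is bounded and $|a-a_n|_k=O(|u|^{n-k-1})$ for $n>k$. This proves (i).

For (ii), the function $b:=\tilde a-a$ is bounded and $\cA b=O(|u|^\infty)$. Assume that all derivatives of $b$ are $O(|u|^n)$, which holds for $n=0$. Differentiating $\cA b$ gives
$$D^j\cA b=\Big(\int_0^1\frac{(1+sDu)^j}{r_s}\,ds\Big)D^jb+\sum_{i<j}O(1)\,D^ib+O(|u|^{n+1}).$$
The first coefficient is $\asymp1$. By induction on $j$, all derivatives of $b$ are $O(|u|^{n+1})$. Thus $b=O(|u|^\infty)$. Finally, $u\circ g/u=\int_0^1Dg(x+su(x))\,ds$ has bounded logarithm, and $\int_x^{\gamma(x)}g^*\omega=\int_{g(x)}^{\gamma(g(x))}\omega$. So $g^*\omega$ is admissible.
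\end{proof}

More generally, we call $\omega=dx/X$ \emph{regular} if $X/u\asymp1$ and $|D^kX|\le C_k|u|^{1-k}$. The coordinate $z:=\int\omega$ then identifies each component with $\R$. In this coordinate $\gamma(z)-z\asymp1$, the derivatives of $\log|u|$ are bounded, and $O(|u|^\infty)$ has the same meaning as in the coordinate $x$.

Let $0<\eta\le1$. A regular form is \emph{$\eta$-invariant} under some bounded maps $g$ commuting with $\gamma$ if
$$g^*\omega/\omega=1+\eta\,O(|u|^\infty)\qquad\text{and}\qquad\int_x^{\gamma(x)}\omega=1+\eta\,O(|u|^\infty).$$
By Lemma \ref{l:log}, admissible forms are $\eta$-invariant with $\eta=\min(1,\sup|u|)$.

Fix a smooth compactly supported function $\zeta\ge0$ with $\sum_{n\in\Z}\zeta(z+n)=1$.

\begin{aver}\label{l:aver}
Let $\omega$ be $\eta$-invariant under $g$. Let $h$ be nondecreasing in $z$, with $h\circ\gamma=h+1$ and $h\circ g-h$ locally constant. Then the convolution $H:=\zeta*h$, taken in the coordinate $z$, satisfies
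$$\partial_zH=1+\eta\,O(|u|^\infty),\qquad H\circ g-H=h\circ g-h+\eta\,O(|u|^\infty).$$
\end{aver}

\begin{proof}
On $z$-intervals of bounded length, $g$ is a translation and $\gamma$ is $T_1$, up to $\eta\,O(|u|^\infty)$. For $z$ near $z_0$,
$$\partial_zH(z)=\int_{[z_0,\gamma(z_0))}\sum_n\zeta(z-\gamma^n(y))\,dh(y).$$
The sum has boundedly many nonzero terms and equals $1+\eta\,O(|u|^\infty)$, and the domain has mass $1$. Next, with $c:=h\circ g-h$,
$$H(g(z))-H(z)-c=\int\big(h(y)-h(z_0)\big)\big[\zeta(g(z)-g(y))Dg(y)-\zeta(z-y)\big]\,dy,$$
because both kernels have integral $1$. The bracket is $\eta\,O(|u|^\infty)$ as a function of $z$, and $|h-h(z_0)|\le C$ on its support.
\end{proof}

\section{Path-connectedness for actions with a finite orbit}\label{s:fixed}

Let an Abelian group $\Gamma$ act on an interval or a circle of any length. Let $G\subset\Gamma$ be a finite set of bounded elements having fixed points. Put $\Gamma_0:=\langle G\rangle$, and let $\Omega$ be the complement of the (nonempty) set of points fixed by $\Gamma_0$. We assume that the components of $\Omega$ have bounded length.

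On a component $I$, each element of $\Gamma_0$ is trivial or has no fixed point. Indeed, an interior boundary point of its fixed set would be moved by another element, contradicting Kopell's lemma. So there is $\gamma_I\in G$ such that every element of $G$ lies between $\gamma_I^{-1}$ and $\gamma_I$ on $I$. Taking the first such element for a fixed ordering of $G$, we have $\gamma_{g(I)}=\gamma_I$ for all $g\in\Gamma$. On $I$ we write $\gamma:=\gamma_I$ and $u:=\gamma-\id$.

\begin{prop}\label{p:fixed}
There are a path of actions $(\rho_s)_{s\in[0,1]}$ starting at the given one, and a homomorphism $g\mapsto Y_g$ from $\Gamma_0$ to smooth vector fields vanishing off $\Omega$, such that:
\begin{itemize}
\item[\rm(i)] $\rho_s(g)=g$ off $\Omega$, and $\rho_s(g)-g=O(|u|^\infty)$ for bounded $g\in\Gamma$;
\item[\rm(ii)] on each component, the $Y_g$ are constant multiples of one nonvanishing field; they are invariant under $\rho_1(\Gamma)$, and $\rho_1(g)=\exp Y_g$ for $g\in\Gamma_0$;
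\item[\rm(iii)] for $g\in G$, the field $Y_g$ is bounded and $|Y_g|+|\rho_s(g)-\id|\le C|g-\id|$.
\end{itemize}
\end{prop}

\begin{proof}
\underline{Step 1: Szekeres' coordinate.} Choose an admissible form $\omega$ on each component. In the coordinate $z$ we have $\gamma=T_1+O(|u|^\infty)$. Moreover $\sum_n|u(\gamma^n(x))|=|I|\le C$. By \eqref{e:comp}, the maps $z\circ\gamma^{-n}+n$ converge to a diffeomorphism $h:I\to\R$ with $h\circ\gamma=h+1$ and
\begin{equation}\label{e:szek}
|\log\partial_zh|_k(x)\le C_{k,N}\sup_{n\ge0}|u(\gamma^{-n}(x))|^N,
\end{equation}
the derivatives being taken in $z$. For each $g\in\Gamma$, the ratio $g^*\omega/\omega$ tends to $1$ at the ends of $I$. Hence $dh=\lim(\gamma^{-n})^*\omega$ is $\Gamma$-invariant, that is, $c_g:=h\circ g-h$ is constant on each component.

\smallskip\noindent\underline{Step 2: the path.} Let $H:=\zeta*h$. By \eqref{e:szek}, $\log\partial_zH$ and $H-h$ are bounded. Use $t:=H$ as a coordinate on each component. The Averaging Lemma \ref{l:aver} gives $g=T_{c_g}+O(|u|^\infty)$. Let $\psi$ be the inverse of $h$, seen as a function of $t$, and put
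$$\psi_s:=(1-s)\psi+s\,\id,\qquad\phi_s:=\psi\circ\psi_s^{-1},\qquad\rho_s(g):=\phi_s^{-1}\,g\,\phi_s .$$
The map $\phi_s$ does not depend on the additive constant in $h$. Both $\phi_s-\id$ and $\log D\phi_s$ are bounded. From $g\circ\psi=\psi\circ T_{c_g}$ we get $\rho_s(g)=\psi_sT_{c_g}\psi_s^{-1}$ and
\begin{equation}\label{e:magic}
\rho_s(g)-T_{c_g}=(1-s)\,(g-T_{c_g})\circ\phi_s .
\end{equation}
Thus $\rho_s(g)-g=O(|u|^\infty)$, in the coordinate $t$ and hence in the coordinate $x$. Setting $\phi_s=\id$ off $\Omega$, we obtain smooth actions. They are bounded and pointwise continuous in $s$, so they form a continuous path. This proves (i).

\smallskip\noindent\underline{Step 3: the vector fields.} In the coordinate $x$, let $Y:=1/DH=u/a+O(|u|^\infty)$ and $Y_g:=c_gY$. Since $\rho_1(g)=T_{c_g}$ in the coordinate $t$, property (ii) holds on $\Omega$. For $g\in G$ we have $|c_g|\le1$, so $Y_g$ is bounded on $\Omega$. Also $|Y_g|$, $|g-\id|$ and $|\rho_s(g)-\id|$ are all comparable to $|c_gu|$.

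It remains to see that $Y_g$ extends smoothly by zero. Let $X_g:=(g-\id)/a_g$ be the smooth bounded field given by Lemma \ref{l:log}(i) for $g$. At each endpoint of a component, $\exp Y_g$ and $\exp X_g$ both have the Taylor series of $g$. The exponential is injective on real formal vector fields vanishing at a point. So $Y_g-X_g$ is bounded and flat at both ends of each component, and therefore extends by zero to a smooth bounded field.
\end{proof}

\begin{rem}\label{r:eta}
Steps 1 and 2 only use that $\omega$ is $\eta$-invariant, and they then give $\rho_s(g)-g=\eta\,O(|u|^\infty)$. Admissibility is used in Step 3.
\end{rem}

Extend $g\mapsto Y_g$ to a homomorphism from $\Gamma$ to the real span of these fields. Then
\begin{equation}\label{e:kill}
g\longmapsto\rho_1(g)\circ\exp(-sY_g),\qquad0\le s\le1,
\end{equation}
is a path of actions which ends at one that is trivial on $\Gamma_0$. Both paths preserve infinite tangency to the identity at a global fixed point.

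\begin{proof}[Proof of the Main Theorem \ref{t:A} for actions with a finite orbit]
On the interval, take $G=\{e_1,\dots,e_d\}$; the two paths lead to the trivial action. On the circle, let $G$ generate the kernel of the rotation number. The paths lead to an action with finite image. This is smoothly conjugate to an action by rotations, and we can move the conjugacy and then the angles to the identity.
\end{proof}

\section{Path-connectedness on the circle}\label{s:circle}

\subsection{General idea and discussion}

We consider a bounded family of actions $\rho$ on the circle. We lift them to actions of $\Gamma:=\Z e_0\oplus\Z^d$ on $\R$, with $e_0$ acting as $T_1$. Let $t=H(x)$ be a diffeomorphism of $\R$ with $H(x+1)=H(x)+Q$, $Q\ge1$. We put
$$F_g:=H\rho(g)H^{-1},\qquad w:=D(H^{-1}),\qquad\eps_i:=F_{e_i}-T_{\tau(e_i)},$$
where $\tau(g)$ is the translation number of $F_g$. Thus $\tau(e_0)=Q$ and $\int_0^Qw\,dt=1$. The \emph{model} is the action $g\mapsto H^{-1}T_{\tau(g)}H$.

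A \emph{word} is a sequence $0=g_0,\dots,g_n$ in $\Z^d$ whose increments are among the $\pm e_i$. It represents the elements of $g_n+\Z e_0$. Its \emph{load} is the largest number of indices $l$ for which $\tau(g_l)$ falls in one set $[t,t+1]+Q\Z$. Let $\ell(g)$ be the least load of a word representing $g$. Then $\ell(-g)=\ell(g)$ and $\ell(g+g')\le\ell(g)+\ell(g')$.

A \emph{chart} is a pair $(H,\delta)$, with $0<\delta<1/10$, such that
\begin{equation}\label{e:dense}
\text{some }g\in\Gamma\text{ satisfies}\quad\tfrac12\le\tau(g)\le\tfrac32\quad\text{and}\quad\ell(g)\le50/\delta .
\end{equation}
A family of charts is \emph{regular} if $w\le C$ and $D\log w$ is bounded. A function of $t$ is \emph{negligible} if it is $O((\delta w)^\infty)$. A regular family is \emph{good} if the $\eps_i$ are negligible. The weight $w$ may be far from constant, so it matters that this is a pointwise condition.

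\begin{prop}\label{p:chart}
Given a good family of charts with $\delta$ small enough, each action is joined to its model by a path of actions whose generators stay within $C_k\delta$ of the initial ones in the $C^k$ norm, for every $k$.
\end{prop}

We call an action on the $t$-line \emph{close} if $e_0$ acts as $T_Q$ and each $e_i$ acts as $T_{\tau(e_i)}$ plus a negligible function. Since $\partial_x=w^{-1}\partial_t$, for a good chart a close action is within $C_k\delta$ of $\rho$ in the original $C^k$ norm. We will refine the chart repeatedly and join consecutive models through close actions.

We first estimate long words. In a regular chart, the sum of the $w(t+\tau(g_l))$ along a word of load $L$ is at most $CL$. Suppose that $L\le100/\delta$, that $|\eps_i|_1\le\delta^3w$ and that $\delta$ is small. Then the errors along the word add up to $O(\delta^2)$, and \eqref{e:comp} gives
\begin{equation}\label{e:word}
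|F_g-T_{\tau(g)}|_k(t)\le C_k\sum_l\ \max_i\sup_{|t'-t-\tau(g_l)|\le1}|\eps_i|_k(t')
\end{equation}
whenever this sum is bounded. In particular, for any close action $F'$,
\begin{equation}\label{e:word2}
|F'_g-T_{\tau(g)}|_k(t)\le C_{k,N}\max_l\big(\delta\,w(t+\tau(g_l))\big)^N .
\end{equation}
We also note that $w\circ F_{e_i}\asymp w$, because $DF_{e_i}\asymp1$ and $D\rho(e_i)\asymp1$.

\subsection{Refining a chart}

The next lemma improves invariance by any power of the displacement, with no loss of derivatives. This is what allows it to be iterated.

\begin{smoo}\label{l:smooth}
Let $\gamma$ be a diffeomorphism of $\R$ with $u:=\gamma-\id>0$, and let $h$ be nondecreasing with $h\circ\gamma=h+1$. Assume that $\sup u$ is small in terms of the $C^{k_*}$ norm of $D\gamma$, for a universal $k_*$. Then there is a smooth diffeomorphism $\hat h$, which commutes with translations as a function of $h$, such that $Y:=1/D\hat h$ satisfies the following.
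\begin{itemize}
\item[\rm(a)] $Y\asymp u$ and $|D^j\hat h|\le C_ju^{-1-4(j-1)/5}$ for $j\ge1$, with constants depending only on $j$ and on this norm.
\item[\rm(b)] For every $N$ there is $k(N)>k_*$ with the following property for $k\ge k(N)$. If $h\circ g=h+c$ and $|Dg-1|\le1/2$, then $E:=\hat h\circ g-\hat h-c$ satisfies
$$u^j|D^jE|(t)\le C\,u(t)^N\sup_{[t-1,t+1]}|Dg-1|_{k-1}\qquad(j\le k),$$
where $C$ depends on $k$, $N$ and the $C^{k-1}$ norms of $D\gamma$ and $Dg$.
\item[\rm(c)] If $\gamma$ is bounded, so is $Y$.
\end{itemize}
\end{smoo}

\begin{proof}
Let $\chi$ be an even bump function supported in $[-1,1]$, equal to $1$ near $0$ and nonincreasing on $\R_+$. Let $K$ be a Schwartz function with integral $1$ and all higher moments zero. Put $K_\sigma(y):=c_\sigma\sigma^{-1}K(y/\sigma)\chi(y/\sigma^{3/4})$, where $c_\sigma$ makes the integral $1$. Its higher moments are $O(\sigma^N)$ for every $N$. Define $\sigma(t)$ and $\hat h=\cM h$ by
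\begin{equation}\label{e:M}
\sigma^{1/4}\int\chi\Big(\frac{y-t}\sigma\Big)\,dh(y)=1,\qquad\cM h(t):=\int h(y)K_{\sigma(t)}(y-t)\,dy .
\end{equation}
Where it is positive, the first expression has logarithmic derivative at least $1/4$ with respect to $\log\sigma$. So $\sigma(t)$ is well defined and smooth. The operator $\cM$ commutes with translations of the source and of the target.

Fix $t_0$, and let $u_0:=u(t_0)$ and $W:=\{|t-t_0|\le u_0^{0.55}\}$. Since $u>0$ and $D^2u$ is bounded, $|Du|\le C\sqrt u$. Thus $u\asymp u_0$ on $W$, and a subinterval of length $l\ge Cu_0$ has $dh$-mass $\asymp l/u_0$. Hence $\sigma_0:=\sigma(t_0)\asymp u_0^{4/5}$, and the kernel is supported well inside $W$.

Let $g_s:=\id+s\f$ for $0\le s\le1$, where $\f(t_0)=0$, $|D\f|\le1/2$ and $\f$ is bounded in $C^k$ on $W$. We study $\Phi(s,t):=\cM(h\circ g_s^{-1})(t)$ for $|t-t_0|\le\sigma_0$.

\smallskip\noindent\underline{Claim 1:} $|\partial_s^i(\sigma_0\partial_t)^j\Phi|\le C_{i,j}\,\sigma_0/u_0$ for $i+j\ge1$.

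\smallskip
After subtracting $h(t_0)$ from $h$ and changing variables, the integrals in \eqref{e:M} become
$$\int\chi\Big(\frac{g_s(y)-t}\sigma\Big)dh(y)\qquad\text{and}\qquad\int h(y)K_\sigma(g_s(y)-t)Dg_s(y)\,dy .$$
We have $|\f(y)|\le|y-t_0|/2$ and $|h(y)|\le C(1+|y-t_0|/u_0)$. So, for $\sigma\asymp\sigma_0$, all derivatives of both integrals with respect to $(s,t/\sigma_0,\log\sigma)$ are $O(\sigma_0/u_0)$. By the implicit function theorem, $\log\sigma$ has bounded derivatives with respect to $(s,t/\sigma_0)$. The claim follows.

\smallskip\noindent\underline{Claim 2:} Given $N'$, if $n$ and then $k$ are large, a primitive $\Theta$ of $a_n/u$ (see \eqref{e:trunc}) satisfies $\Phi(s,t)=\Theta(g_s^{-1}(t))+O(u_0^{N'})$.

\smallskip
Here we assume that $u_0$ is small in terms of $n$; otherwise, what we deduce below already follows from Claim 1. On $W$ we have $D\Theta\asymp1/u_0$, $\Theta\circ\gamma=\Theta+1+O(u_0^n)$ and $|D^j\Theta|\le Cu_0^{-(j+1)/2}$ for $1\le j\le n$. The same derivative bounds hold for $\Theta_s:=\Theta\circ g_s^{-1}$.

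View $h-\Theta$ as a function of $z=\Theta$. Since $h$ is monotone, this function differs from its unit translate by $O(u_0^n)$ in $L^1$ on each unit interval. The $z$-length of $W$ is at most $1/u_0$. Hence $h=\Theta+p\circ\Theta+r$ on $W$, where $p$ is $1$-periodic and $r$ has $L^1(dz)$ norm $O(u_0^{n-2})$. We choose the constant in $\Theta$ so that $p$ has mean zero; then $|p|\le C$.

We now integrate the three terms of $h\circ g_s^{-1}$ against the kernel. By Taylor's formula and the moment conditions, the first gives $\Theta_s(t)+O(\sigma_0^nu_0^{-(n+1)/2})$, an error $O(u_0^{(3n-5)/10})$. In the variable $z=\Theta_s$, the kernel lives at the scale $\sigma_0/u_0\asymp u_0^{-1/5}$. So $n-1$ integrations by parts bound the second by $O(u_0^{(n-1)/5})$. The third is $O(u_0^{n-2})$. This proves the claim.

\smallskip
Take $s=0$. Claim 1 gives the derivative bounds in (a). Interpolating between the two claims with $N'=2$ gives $D\hat h=D\Theta+O(1)$, so $Y\asymp u$; this fixes $k_*$. With $N'$ large, interpolation shows that $Y-u/a_n$ is bounded in any prescribed $C^j$ norm. This gives (c).

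For (b), write $g=T_b\circ\tilde g$ with $\tilde g(t_0)=t_0$. Then $\hat h\circ g-c=\cM(h\circ\tilde g^{-1})\circ\tilde g$. Let $\nu:=\min(1,2\sup_W|Dg-1|_{k-1})$, which we may assume positive, and $\f:=(\tilde g-\id)/\nu$. Then
$$E(t)=\int_0^\nu\frac{d}{ds}\,\Phi(s,g_s(t))\,ds .$$
Claim 1 gives $u_0^k|D^kE(t_0)|\le C\nu u_0^{(k-1)/5}$. By Claim 2, $\Phi(s,t_0)$ is constant in $s$ up to $O(u_0^{N'})$, and by Claim 1 its second derivative is $O(1/u_0)$. Interpolation in $s$ gives $|E(t_0)|\le C\nu u_0^{N'/2-1}$. We let $t_0$ vary and interpolate on intervals of length $u$ to obtain (b).
\end{proof}

Given a chart, set
$$\kappa:=\max\{\tau(g):\ \ell(g)\le100/\delta,\ \tau(g)\le\delta\}\ \ge0 .$$
The maximum exists because only finitely many words have load at most $100/\delta$. Suppose $\kappa>0$, and pick an element $\gamma$ realizing it. An invariant probability measure on the circle provides a nondecreasing $h$ with $h\circ F_g=h+\tau(g)/\kappa$ for all $g$. Apply the Smoothing Lemma to $F_\gamma$ and $h$. The \emph{refinement} of the chart is $(\hat h\circ H,\delta/2)$. Its translation numbers are $\tau/\kappa$, so loads do not increase and $\gamma$ satisfies \eqref{e:dense}. Its weight is $w'=Yw$.

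Let $k_0:=k(4)$.

\begin{lem}\label{l:iter}
Consider a good family of charts with $|\eps_i|_{k_0}\le\delta^3w$ and $\delta\le\delta_*$, where $\delta_*$ depends only on the bounds for the actions and on the regularity bounds. Then the successive refinements are defined as long as $\kappa>0$. Together they form a good family, and the associated $F_\gamma$ and $Y$ are bounded.
\end{lem}

\begin{proof}
By \eqref{e:word}, $F_\gamma=T_\kappa+O(\delta^2)$ in $C^{k_0}$. So $0<u\le2\delta$ and the Smoothing Lemma applies. Primes will refer to the refinement; note that $\partial_{t'}=Y\partial_t$.

Let $R_j:=\sup|D\log w|_{j-1}$. Since $\log w'=\log w+\log Y$, property (a) gives
\begin{equation}\label{e:reg}
R_j'\le C_j\delta R_j+C_j\delta^{1/5}.
\end{equation}
For small $\delta_*$, we get $R_1'\le\max(R_1,1)$ and $w'\le w$. These are the only bounds on the chart used in \eqref{e:word}. Property (b) gives $|\eps_i'|_{k_0}\le Cu^4\max_i\sup_{[t-1,t+1]}|\eps_i|_{k_0}$, while $w'\asymp uw$. So, for small $\delta_*$, the suprema of $|\eps_i|_{k_0}/(\delta^3w)$ and of $|\eps_i|_{k_0}/(\delta w)^3$ do not increase. Thus the construction can be iterated, and $|\eps_i|_{k_0}\le C(\delta w)^3$ at all stages.

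As $\delta$ is halved at each stage, \eqref{e:reg} shows that the family of all refinements is regular. The identity $\log DF_g=\log D\rho(g)\circ H^{-1}+\log w-\log w\circ F_g$ then shows, by induction on the order, that the $F_{e_i}$ are bounded. By interpolation, $|\eps_i|_k\le C_k(\delta w)^2$ for every $k$. By \eqref{e:word} the maps $F_\gamma$ are bounded, and by (c) so are the $Y$.

Property (b) now applies with uniform constants at every order. For $k\ge k(N+1)$, it shows that each refinement multiplies $\max_i\sup|\eps_i|_k/(\delta w)^N$ by at most $C_{k,N}\delta$. The product of the factors $\max(1,C_{k,N}2^{-n})$ is finite, so the family is good.
\end{proof}

\subsection{Joining consecutive models}

If $\kappa$ is much smaller than $\delta$, the action is almost periodic.

\begin{lem}\label{l:gap}
Assume $\kappa<\delta/10$. Then there is a surjective homomorphism $m:\Gamma\to\Z$ such that, with $q:=m(e_0)$ and $\lambda:=Q/q$, we have $\delta\le\lambda\le2$ and
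\begin{equation}\label{e:gap}
|\tau(g)-\lambda m(g)|\le\kappa\qquad\text{whenever }\ell(g)\le50/\delta .
\end{equation}
Moreover, a word whose terms have distinct values of $m$ modulo $q$ has load at most $3/\delta$.
\end{lem}

\begin{proof}
Measure distances between elements by those between their values of $\tau$ in $\R/Q\Z$. By the definition of $\kappa$, if $\ell(g-g')\le100/\delta$ and $g,g'$ are within $\delta$, then they are within $\kappa$.

Let $S\subset\Z^d$ be maximal among the connected sets containing $0$ whose elements are more than $\delta$ apart. Then $\ell\le2/\delta$ on $S$. By maximality, each neighbor of an element of $S$ is within $\delta$ of $S$, hence within $\kappa$. By induction along a word, every $g$ with $\ell(g)\le90/\delta$ is within $\kappa$ of $S$: at each step it is within $2\kappa$, hence within $\kappa$.

List $\tau(S)+Q\Z$ increasingly as $(c_j)_{j\in\Z}$, with $c_{j+q}=c_j+Q$. If $\ell(g)\le50/\delta$, then each $c_j+\tau(g)$ is within $\kappa$ of a unique $c_{j'}$. The map $j\mapsto j'$ is strictly increasing and commutes with adding $q$, so $j'=j+m(g)$. Since $3\kappa<\delta$, the function $m$ is additive where it is defined. Following words, we see that it is the restriction of a homomorphism, which maps $S+\Z e_0$ onto $\Z$. Averaging over $j$ gives \eqref{e:gap}. Clearly $\lambda\ge\delta$, and \eqref{e:dense} gives $\lambda\le2$.

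The last assertion follows by induction on the length. The load is at most $3/\delta+1$, so by \eqref{e:gap} the terms lie within $\kappa$ of distinct points of $\lambda\Z/Q\Z$.
\end{proof}

\begin{link}\label{l:link}
Consider a chart of the family given by Lemma \ref{l:iter}, with $\delta$ small. If $\kappa>0$, the model of its refinement is joined to $T_\tau$ by a path of close actions. If $\kappa=0$, the same holds for the action $F$ itself.
\end{link}

\begin{proof}
\underline{Step 1: convex interpolation.} Let $F'$ be a close action. Assume that a diffeomorphism $\theta$ commuting with $T_Q$ satisfies
\begin{equation}\label{e:tame}
\theta\circ F'_g=\theta+\tau'(g),\qquad|D^k\log D\theta|\le C_k\delta^{-k}\quad(k\ge1),
\end{equation}
for some homomorphism $\tau'$. We claim that $F'$ is joined to $T_\tau$ through close actions. Put $\theta_s:=(1-s)\theta+s\,\id$ and $\tau_s:=(1-s)\tau'+s\tau$. If $\eps'_i:=F'_{e_i}-T_{\tau(e_i)}$, then $\theta_s\circ F'_{e_i}=\theta_s+\tau_s(e_i)+s\eps'_i$. So $\theta_s^{-1}T_{\tau_s(e_i)}\theta_s(t)$ is obtained from $F'_{e_i}(t)$ by flowing along $s/D\theta_s$ for the time $-\eps'_i(t)$. The $k$-th derivative of this field is $O(\delta^{-k})$ for $k\ge0$. Hence the actions $\theta_s^{-1}T_{\tau_s}\theta_s$ are close, as claimed.

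If $\kappa>0$, the refined model is $F'_g:=\exp(\tau(g)Y/\kappa)$ in the coordinate $t$. It is close, because the refinement is good. If $\kappa\ge\delta/10$, then $Y\asymp u\asymp\delta$, so $\theta:=\kappa\hat h$ satisfies \eqref{e:tame} and we are done. From now on, $\kappa<\delta/10$.

\smallskip\noindent\underline{Step 2: a spanning tree.} Let $m,q,\lambda$ be as in Lemma \ref{l:gap}, and $m_i:=m(e_i)$. Consider the connected graph on $\Z/q\Z$ with edges $(j,j+m_i)$. Give each edge the larger of the values $w(j\lambda)$ at its two ends, which are comparable. Choose a spanning tree of minimal total weight. By minimality, the tree path between the ends of an edge uses no heavier edge.

For $j\in\Z$, let $\xi_j\in\Gamma$ be the element with $m(\xi_j)=j$ represented by the tree path from $0$ to $j$. Then $\ell(\xi_j)\le3/\delta$ and $\xi_{j+q}=\xi_j+e_0$. The elements
$$g_{j,i}:=\xi_j+e_i-\xi_{j+m_i}$$
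generate $\Gamma_0:=\ker m$. They belong to the finite set $G:=\{g\in\Gamma_0:\ell(g)\le10/\delta\}$, on which $|\tau|\le\kappa$.

Call \emph{window} an interval of length $5$. For a close action, the elements $\xi_j$ are bounded, have derivative $1+O(\delta^\infty)$, and can send any point into any window. Represent $g_{j,i}$ by the edge followed by the tree path back to $j$. Then \eqref{e:word2} shows that, for a close action,
\begin{equation}\label{e:loop}
|F'_{g_{j,i}}-T_{\tau(g_{j,i})}|\le C_N(\delta w(j\lambda))^N\quad\text{on the window centered at }j\lambda .
\end{equation}

The next two steps either conclude or lead to the following situation $(*)$. We have a close action $F'$ that preserves commuting vector fields $Y_g$, additive in $g\in\Gamma_0$, with $F'_g=\exp Y_g$. For $g\in G$ these fields are bounded and $O(\delta^\infty)$, and
\begin{equation}\label{e:key}
\sup_\R|Y_{g_{j,i}}|\le C_N(\delta w(j\lambda))^N .
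\end{equation}

\smallskip\noindent\underline{Step 3: the case $0<\kappa<\delta/10$.} Let $y:=\max Y\le C\delta$. Since $F'$ preserves $Y$, the maximum of $Y$ on each window is at least $y/2$.

Suppose that $\osc_WY<y^{3/2}$ for some window $W$. On $W$ we then have $Y\asymp y$ and, by interpolation, $|D^kY|\le C_ky^{5/4}$ for $k\ge1$. So $D\log Y$ is bounded on $W$. Transporting by the $F'_{\xi_j}$, it is bounded everywhere, and Step 1 applies with $\theta=\kappa\hat h$.

Otherwise, $\osc_WY\ge y^{3/2}$ for every window. Put $Y_g:=\tau(g)Y/\kappa$ for $g\in\Gamma_0$. For $g\in G$, the number $s:=\tau(g)/\kappa$ lies in $[-1,1]$. By interpolation $|DY|\le Cy^{3/4}$, so $|F'_g-\id-sY|\le C|s|y^{7/4}$. Hence $\osc_W(F'_g-\id)\ge|s|y^{3/2}/2$, and
$$\sup_\R|Y_g|=|s|y\le(|s|y^{3/2})^{2/3}\le C\sup_W|F'_g-T_{\tau(g)}|^{2/3}$$
for every window $W$. With \eqref{e:word2} and \eqref{e:loop}, this gives $(*)$.

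\smallskip\noindent\underline{Step 4: the case $\kappa=0$.} Now $\tau=\lambda m$, so $\Gamma_0$ has a global fixed point $p$, which we take with $|p|\le3$. The intervals $J_j$ between $F_{\xi_j}(p)$ and $F_{\xi_{j+1}}(p)$ have length at most $3$, and $J_j=F_{\xi_j}(J_0)$. For $g\in G$, transporting by the $F_{\xi_j}$ gives $\sup_\R|F_g-\id|\le C\sup_W|F_g-\id|$ for every window $W$. By \eqref{e:loop},
$$\sup_\R|F_{g_{j,i}}-\id|\le C_N(\delta w(j\lambda))^N .$$

Apply Proposition \ref{p:fixed} on $\R/Q\Z$, choosing the admissible forms on $J_0$ and pushing them to $J_j$ by $F_{\xi_j}$. The conjugacy $\phi_s$ on $J_j$ is then the transport of that on $J_0$. So, on $J_j$,
$$\rho_s(e_i)=F_{\xi_{j+m_i}}\circ\rho_s(g_{j,i})\circ F_{\xi_j}^{-1}.$$
By (iii), this differs from $F_{e_i}$ by at most $C_N(\delta w(j\lambda))^N$. By (i) the difference is bounded, so by interpolation it is negligible. Thus the $\rho_s$ are close, and $F':=\rho_1$ satisfies $(*)$ by (ii) and (iii).

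\smallskip\noindent\underline{Step 5: from $(*)$ to a periodic action.} Extend $g\mapsto Y_g$ linearly to $\Gamma\otimes\R$ by setting $Y_{e_0}=0$. Then
$$Y_{\xi_j}=\frac1q\sum_{l=0}^{q-1}Y_{\xi_j+\xi_l-\xi_{j+l}}$$
is an average of fields $Y_g$ with $g\in G$. So the $Y_{\xi_j}$, and hence the $Y_{e_i}$, are $O(\delta^\infty)$. The actions $F^s_g:=F'_g\circ\exp(-sY_g)$ need not be close, and we correct them by a conjugacy.

Let $\chi\ge0$ be a bump function supported in $[-3,3]$ and positive on $[-2,2]$. Put
$$\chi_j(t):=\frac{\chi(t-\tau(\xi_j))}{\sum_l\chi(t-\tau(\xi_l))},\qquad\xi(t):=\sum_j\chi_j(t)\,\xi_j,\qquad\Psi_s(t):=\exp(-sY_{\xi(t)})(t).$$
The points $\tau(\xi_j)$ are within $\lambda/10$ of $j\lambda$, so $\sum_j|D^k\chi_j|\le C_k$. Hence $\Psi_s=\id+O(\delta^\infty)$ is a diffeomorphism, and it commutes with $T_Q$. With $t_i:=F'_{e_i}(t)$, we have
$$F^s_{e_i}\Psi_s(t)=\exp(-sY_{e_i+\xi(t)})(t_i),\qquad\Psi_sF'_{e_i}(t)=\exp(-sY_{\xi(t_i)})(t_i).$$
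These two points differ by at most $\sup|Y_b|$, where
$$b:=e_i+\xi(t)-\xi(t_i)=\sum_j\chi_j(t)\,g_{j,i}+\sum_j\big(\chi_j(t)-\chi_{j+m_i}(t_i)\big)\xi_{j+m_i}.$$
Only indices with $|t-j\lambda|\le5$ contribute. By \eqref{e:key}, the first sum contributes at most $C_N(\delta w(t))^N$. So does the second, because
$$t_i-\tau(\xi_{j+m_i})=t-\tau(\xi_j)+\eps'_i(t)+\tau(g_{j,i})$$
and $|\tau(g_{j,i})|\le\sup|Y_{g_{j,i}}|$. By interpolation, the actions $\Psi_s^{-1}F^s\Psi_s$ are close.

At $s=0$ we have $F'$. At $s=1$ we have a close action $F''$ that is trivial on $\Gamma_0$. The map $\theta:=\frac1q\sum_{j=0}^{q-1}F''_{\xi_j}$ satisfies $\theta\circ F''_g=\theta+\lambda m(g)$, and $D\theta=1+O(\delta^\infty)$ by \eqref{e:word2}. Step 1 completes the path.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:chart}]
For small $\delta$, a good family satisfies the hypotheses of Lemma \ref{l:iter}. The Linking Lemma joins the $n$-th model to the next one, within distance $C_k2^{-n}\delta$ of $\rho$. If $\kappa$ vanishes at some stage, it joins the last model to $\rho$. Otherwise the infinite concatenation converges to $\rho$.
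\end{proof}

\subsection{Irrational rotation numbers}

\begin{lem}\label{l:start}
If some element has an irrational rotation number, then $\rho$ has a good sequence of charts with $\delta\to0$.
\end{lem}

\begin{proof}
Some generator $f$ has an irrational translation number. Let $p_n/q_n$ be a convergent with $n$ even, $\gamma:=f^{q_n}-p_n$, $v:=\gamma-\id>0$ and $\mu:=\max v$. By Denjoy's theorem, $\mu\to0$ as $n\to\infty$. Yoccoz \cite{Yo1} proved that, with constants independent of $n$,
$$|\log D\gamma|\le C\mu^{1/2},\qquad|D^k\log D\gamma|\le C_k(\mu^{1/2}/v)^k\quad(k\ge1).$$
Put $\delta:=\mu^{1/4}$ and $t:=\delta\int dx/v$, so that $w=v/\delta\le1$. These estimates show that the functions $w^{k-1}D_x^kw$ are bounded for $k\ge1$. Hence $\partial_t\log w$ is bounded, and $F_\gamma$ is bounded with displacement $\asymp\delta$. For a generator $g$, commutativity gives
$$\log DF_g=\log Dg(x)-\log\int_0^1Dg(x+sv(x))\,ds .$$
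This is a smooth function of $(x,v)$ vanishing at $v=0$. So $|DF_g-1|_k\le C_kv$.

Apply the Smoothing Lemma to $F_\gamma$ and to the distribution function of the invariant measure, normalized by $h\circ F_\gamma=h+1$. The new coordinate is regular uniformly in $n$, as in \eqref{e:reg}. It has weight $w'\asymp v$ and errors $|\eps_i|_{k_0}\le C\delta^4v$. The points $jf$, $0\le j\le q_n$, have translation numbers at least $\tau(\gamma)=1$ apart modulo $Q$, so $\ell(\gamma)\le2$. For large $n$ we thus get a chart with $\delta\le\delta_*$ and $|\eps_i|_{k_0}\le\delta^3w'$.

A single chart is a good family. We apply Lemma \ref{l:iter} to it. The process never stops, since $\kappa=0$ would force $\tau=\lambda m$ by Lemma \ref{l:gap}.
\end{proof}

By Proposition \ref{p:chart}, the models of these charts converge to $\rho$ and are eventually joined to it by paths. They are smooth conjugates of the action by rotations with the same rotation numbers. This proves the density statement of the Introduction and completes the proof of the Main Theorem \ref{t:A}.

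\section{Local path-connectedness}\label{s:local}

We must show that, for every neighborhood $U$ of an action $\rho$, the path component of $\rho$ in $U$ is a neighborhood of $\rho$. The following apparently weaker property suffices:
\begin{itemize}
\item[(P)] for every sequence $\rho_j\to\rho$ and every neighborhood $U$ of $\rho$, infinitely many $\rho_j$ lie in one path component of $U$.
\end{itemize}
Indeed, take a neighborhood basis $U=U_1\supset U_2\supset\cdots$. Extract nested infinite sets $J_n$ of indices such that the $\rho_j$, $j\in J_n$, lie in one component of $U_n$. Choose $j_n\in J_n$, and join $\rho_{j_n}$ to $\rho_{j_{n+1}}$ in $U_n$. This gives a path in $U$ from $\rho_{j_1}$ to $\rho$. So every sequence tending to $\rho$ meets the component of $\rho$.

A convergent sequence is a bounded family, so all our estimates apply to it. We pass to subsequences freely.

\subsection{Three reductions}

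\emph{Irrational rotation numbers.} Let $(H_n,\delta_n)$ be given by Lemma \ref{l:start}. If $n=n(j)$ tends to infinity slowly enough, the pairs $(H_n,\delta_n/2)$ form a good family of charts for the $\rho_j$. (Halving $\delta$ preserves \eqref{e:dense}, since the load of a word at most doubles under a small change of $\tau$.) Proposition \ref{p:chart} joins $\rho_j$ and $\rho$ to their models in $H_n$, by paths whose diameters tend to $0$. For slow enough $n(j)$, moving the translation numbers linearly joins these two models by such a path as well. So (P) holds.

\smallskip
\emph{From finite orbits to fixed points.} Suppose that $M$ is the circle and that all rotation numbers of $\rho$ are rational. Write $\Gamma=\Gamma_0\oplus\Z a$, where $\Gamma_0$ is the kernel of the translation number and $a$ moves points to the right. For $\rho'$ near $\rho$, the map $\rho'(a)$ is conjugate to $T_1$ by a diffeomorphism of $\R$ depending continuously on $\rho'$: define it on a fundamental domain with a cut-off, and extend it equivariantly. This turns $\rho'$ into a circle action $R\rho'$ of $\Gamma_0\simeq\Z^d$, and $R\rho$ has a global fixed point.

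Exchanging the roles of $a$ and $e_0$ gives a continuous map $R'$ defined near $R\rho$. We can arrange that $R'R\rho'$ is the conjugate of $\rho'$ by a circle diffeomorphism which tends to the identity as $\rho'\to\rho$. So (P) at $R\rho$ implies (P) at $\rho$. We therefore assume that $\rho$ has a global fixed point.

\smallskip
\emph{Reduction to one block.} Suppose that the $\rho_j$ have global fixed points. Call such a point \emph{flat} if all generators are infinitely tangent to the identity there. A \emph{block} is the closure of a component of the complement of the flat points.

Fix a small $\eta>0$. Call a block of $\rho_j$ small if the generators move its points by at most $\eta$. Apply Proposition \ref{p:fixed} and \eqref{e:kill} to the restriction of $\rho_j$ to the union of the small blocks, extended by the identity. This makes the action trivial there, through a path that is $C^\infty$-small with $\eta$, uniformly in $j$.

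At most $1/\eta$ blocks remain. We may assume that their number is constant, that they converge to intervals, and that the modified actions converge to an interior point of $U$. Moving the flat endpoints linearly and conjugating each block affinely, we bring the blocks to these limit intervals by paths whose diameters tend to $0$.

It now suffices to prove (P) on each interval, through paths that remain flat at the flat endpoints. All the paths below do so. We are left with two situations: each $\rho_j$ consists of a single block, or $M$ is the circle and no $\rho_j$ has a global fixed point.

\subsection{Relative translation numbers}

In the first situation, consider the fields $Y_g$ of Proposition \ref{p:fixed} for $G=\{e_1,\dots,e_d\}$. At an interior global fixed point one of them is not flat. So this point is isolated, and Taylor expansions show that the ratios between the $Y_g$ are the same on both sides. Hence $Y_g=\tau_j(g)Y$ for a single nonzero linear form $\tau_j$. In the second situation, let $\tau_j\neq0$ be the translation number of the lift of $\rho_j$ near that of $\rho$.

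Reordering and inverting generators, and rescaling, we may assume that $\tau_j(e_1)=1$, $|\tau_j(e_i)|\le1$ and $\tau_j\to\tau$. If $n<\tau_j(g)<n'$ with $n,n'$ integers, then $\rho_j(g)$ lies between $\rho_j(ne_1)$ and $\rho_j(n'e_1)$. The same holds in the limit.

Let $\gamma:=\rho(e_1)$ and $u:=\gamma-\id$. We deduce that the zeros of $u$ are global fixed points. Applying the above to the multiples of $g$, we also get $h\circ\rho(g)=h+\tau(g)$ on each component of $\{u\ne0\}$, where $h$ is Szekeres' coordinate for $\gamma$. In particular, $\rho$ is trivial on $\ker\tau$.

\subsubsection{The case where $\tau(\Z^d)$ is cyclic}

Write $\Z^d=\ker\tau\oplus\Z a$, and let $G$ be a basis of $\ker\tau$. Then $\rho_j(g)\to\id$ for $g\in G$. We deform $\rho_j$ into an action trivial on $G$, by a path whose diameter tends to $0$.

If all $\rho_j(g)$, $g\in G$, have fixed points, this is done by Proposition \ref{p:fixed} and \eqref{e:kill}, with $Y_a=0$.

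Otherwise, let $g_0\in\pm G$ have the largest translation number. Its displacement $u_j$ is positive and tends to $0$. Apply the Averaging Lemma \ref{l:aver} to an admissible form for $\rho_j(g_0)$ and to the distribution function of an invariant measure. We get a regular coordinate $H$ with $w\asymp u_j$ and errors $\eta_jO(w^\infty)$, where $\eta_j:=\sup u_j$. With $\delta:=1/|\log\eta_j|$ these are good charts, and \eqref{e:dense} holds for $g_0$. Proposition \ref{p:chart} leads to the model. This lies in the flow of $Y=1/DH=u_j/a_j+O(u_j^\infty)$, which tends to $0$ in $C^\infty$. The elements of $G$ have times in $[-1,1]$, and we shrink these times to $0$.

The resulting action is determined by the image of $a$, which tends to $\rho(a)$. Convex interpolation of this single diffeomorphism proves (P).

\subsubsection{The case where $\tau(\Z^d)$ is dense}

On each component of $\{u\ne0\}$, Szekeres' coordinates built from the two ends conjugate the action to the same dense group of translations. So they differ by a constant, and \eqref{e:szek} holds from both ends.

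Let $\omega_j=a_j\,dx/u_j$ be given by Lemma \ref{l:log}(i) for $\rho_j(e_1)$. We may assume $a_j\to a$, so that $\omega:=a\,dx/u$ is admissible for $\gamma$. As in \cite{BE}, we glue at points where the displacement reaches a new maximum. Let $\eta=1/n$. In each of the finitely many components where $\max|u|>\eta$, let $x_-$ and $x_+$ be the first and last points where $|u|=\eta$. Let $\chi$ equal $1$ on the intervals $[x_-,x_+]$, decrease to $0$ on the adjacent fundamental domains with bounded derivatives in $z$, and vanish elsewhere. Put
$$\omega^\eta:=\omega+\chi\,(dh-\omega),\qquad\omega_j^\eta:=\omega_j+\chi\,(dh-\omega).$$

The forms $\omega^\eta$ are regular, uniformly in $\eta$. They are exactly invariant on $[x_-,x_+]$, except within two fundamental domains of $x_\pm$. Everywhere else $|u|\le C\eta$, and $\omega^\eta/\omega=1+O(|u|^\infty)$ by \eqref{e:szek} from the appropriate end. So the $\omega^\eta$ are $\eta$-invariant under the generators, with uniform constants.

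For fixed $\eta$, we have $\omega_j^\eta\to\omega^\eta$ on compact subsets of $\{u\ne0\}$. Outside a large enough such subset, $\omega_j^\eta=\omega_j$ and $|u_j|\le2\eta$ for large $j$. Hence, if $j(\eta)$ grows fast enough, the forms $\omega_j^\eta$ with $j\ge j(\eta)$ are $\eta$-invariant under the generators of $\rho_j$, again with uniform constants. For fixed $\eta$ they are also admissible, uniformly in $j$.

In the first situation, apply Proposition \ref{p:fixed} and Remark \ref{r:eta} with these forms. In the second, apply the Averaging Lemma and Proposition \ref{p:chart} with $\delta=1/|\log\eta|$. In both, $\rho_j$ is joined to an action $g\mapsto\exp(\tau_j(g)Y_j)$ by a path that is small with $\eta$, uniformly in $j\ge j(\eta)$. Fix $\eta$ so small that, for large $j$, these paths stay in a closed neighborhood of $\rho$ interior to $U$. The fields $Y_j$ are now bounded, so we may assume that $Y_j\to Y$. For large $j$, the segment from $(\tau_j,Y_j)$ to $(\tau,Y)$ gives a path in $U$. This proves (P), and the Main Theorem \ref{t:B}.

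\section{Finite regularity}\label{s:finite}

We now prove Theorem C. We write $\f=o_k(|u|^n)$ if $|u|^j|D^j\f|=o(|u|^n)$ for $j\le k$, uniformly as $u\to0$.

\subsection{Actions with a finite orbit}

Let $\rho$ be a $C^r$ action, $r\ge2$, and let $\gamma$ be an element with fixed points, with $u:=\gamma-\id$. We first construct a $C^r$ vector field $X$ such that $X/u\asymp1$ where $u\neq0$, $X=0$ elsewhere, and $\omega:=dx/X$ satisfies, for each generator $g$,
\begin{equation}\label{e:fin}
\int_x^{\gamma(x)}\omega=1+o_r(|u|^{r-1}),\qquad g^*\omega/\omega=1+o_{r-1}(|u|^{r-1}).
\end{equation}

When $|u(x)|$ is small, let $P_x$ be the Taylor polynomial of degree $r$ of $\gamma$ at $x$. Put $X_x:=(P_x-\id)/a_r$, where $a_r$ is given by \eqref{e:trunc} for $P_x$. These are bounded smooth fields near $x$, and they depend continuously on $x$. Within distance $O(|u(x)|)$ of $x$, we have $\exp X_x-\gamma=o_r(|u|^r)$.

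\smallskip\noindent\underline{Claim:} Let $Z,Z'$ be bounded smooth fields of size $O(|u(x)|)$ at $x$. If $\exp Z-\exp Z'=o(|u(x)|^r)$ between $x$ and $\gamma(x)$, then $Z-Z'=o_r(|u(x)|^r)$ within distance $O(|u(x)|)$ of $x$.

\smallskip
Rescale by $|u(x)|$. The fields become affine with bounded coefficients, up to $o(1)$. Their difference becomes a polynomial $R$ of degree at most $r$, up to $O(|u|^r)$ in $C^r$. The time-$1$ maps differ by $o(|u|^{r-1})$. An affine field is determined by its time-$1$ map, so $R=o(1)$. Let $A$ be the affine part of $Z$ and $b$ its slope. By variation of constants, the time-$1$ maps differ by
$$\int_0^1e^{(1-s)b}\,R\circ\exp(sA)\,ds+o(\|R\|)+O(|u|^r).$$
This operator on polynomials is triangular, with positive diagonal. So $\|R\|=o(|u|^{r-1})$, which is the claim.

\smallskip
The claim gives $X_y-X_x=o_r(|u|^r)$ for $y$ within two fundamental domains of $x$. Applied to the pull-back of $X_{g(x)}$ by the Taylor polynomial of $g$, it gives $g^*X_{g(x)}-X_x=o_{r-1}(|u|^r)$ there. In each component of $\{u\ne0\}$, choose an orbit $(x_n)$ of $\gamma$. Glue the $X_{x_n}$ by a partition of unity whose $j$-th derivatives are $O(|u|^{-j})$. At the finitely many $x_n$ where $|u|$ is not small, use any smooth field with the sign of $u$.

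The resulting field satisfies $X-X_x=o_r(|u|^r)$ near $x$, and hence \eqref{e:fin}. For $j\le r$, the function $x\mapsto D^jX_x(x)$ is continuous near the fixed set. It vanishes at the non-isolated fixed points, where $P_x=\id$. So $X$ extends by zero to a $C^r$ field.

We now follow Steps 1 and 2 of Proposition \ref{p:fixed} with $G=\{\gamma\}$. The coordinate $z$ is $C^{r+1}$, with bounded derivatives at the scale $|u|$. Since $r\ge2$, the sums of $|u|^{r-1}$ along orbits are bounded. So $h$ is $C^r$, $\log\partial_zh$ is bounded in $C^{r-1}$, and $dh$ is invariant. The two formulas in the proof of the Averaging Lemma give
$$\partial_zH=1+o_r(|u|^{r-1}),\qquad H\circ g-H-c_g=o_r(|u|^{r-1}).$$
Formula \eqref{e:magic} loses no derivative, and the change from $t$ to $x$ is $C^{r+1}$. Hence $\rho_s(g)-g=o_r(|u|^r)$, uniformly in $s$. So $(\rho_s)$ is a continuous path of $C^r$ actions, all topologically conjugate to $\rho$. The action $\rho_1$ preserves the $C^r$ field $Y=X/\partial_zH=X+o_r(|u|^r)$, and $\rho_1(\gamma)=\exp Y$.

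Take a basis of the subgroup of elements with fixed points, and let $\gamma$ be one of its members. Let $l$ be the real linear form on $\Z^d$ equal to $1$ on $\gamma$ and to $0$ on the other members. The path $\rho_1(g)\circ\exp(-s\,l(g)Y)$ makes $\gamma$ trivial and leaves the other members unchanged. We repeat this for each member. As in Section \ref{s:fixed}, every $C^r$ action with a finite orbit is thus joined to the trivial one. This proves the first assertion of Theorem C.

\subsection{$C^2$ actions with an irrational rotation number}

It remains to show that such an action is a $C^2$ limit of conjugates of actions by rotations. The path component of the trivial action is then dense, and the space is connected.

Let $\gamma=f^{q_n}-p_n$ and $v=\gamma-\id$ be as in Lemma \ref{l:start}. Denjoy's distortion estimates give $|\log D\gamma|\le C$. They also give $v\,|D\log D\gamma|\le C$, because the first $q_n$ images under $f$ of $[x,\gamma(x))$ are disjoint in the circle. Put
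$$\omega:=\Big(\frac1{\gamma(x)-x}-\frac1{\gamma^{-1}(x)-x}\Big)dx=\frac{dx}X .$$
Then $X\asymp v$ and $|DX|+|XD^2X|\le C$. For a generator $g$, let
$$R(x,y):=\frac{Dg(x)}{g(y)-g(x)}-\frac1{y-x}.$$
As $y-x\to0$, Taylor's formula gives $R=-\frac12D\log Dg(x)+o(1)$, and both partial derivatives of $R$ are $o(1/|y-x|)$. By commutativity,
$$g^*\omega-\omega=\big(R(x,\gamma(x))-R(x,\gamma^{-1}(x))\big)\,dx .$$
Hence $g^*\omega/\omega=1+o_1(v)$ as $n\to\infty$.

Let $h$ be the distribution function of the invariant measure, with $h\circ\gamma=h+1$. Put $H:=\zeta*h$ in the coordinate $z=\int\omega$. This time, we take $\zeta\ge0$ of integral $1$ and positive on a long enough fixed interval. Then $\partial_zH\asymp1$, with bounded derivatives. The second formula in the proof of the Averaging Lemma gives $H\circ g-H-c_g=o_2(v)$. Since $H$ is $C^3$ with bounded derivatives at the scale $v$, we obtain $H^{-1}T_{c_g}H-g=o_2(v^2)$. This tends to $0$ in the $C^2$ topology, and Theorem C follows.

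\end{document}
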